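\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem{ntn}[thm]{Notation}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\sL}{\mathscr L}
\newcommand{\HH}{\mathrm H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
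\newcommand{\ii}{\mathrm i}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\con}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title[The Kodaira problem for $K_X$ semiample minus nef]{The Kodaira problem for K\"ahler spaces whose canonical class is semiample minus nef}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler spaces, nef anticanonical class, algebraic approximation, locally trivial deformations, Poisson structures}
\subjclass[2020]{32J27, 14E30, 32G05}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a compact K\"ahler klt pair such that $L-(K_X+\Delta)$ is nef for some semiample $L$.
We prove that $X$ has a locally trivial deformation over a smooth base in which the projective fibres are dense.
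This solves the Kodaira problem for klt pairs with nef anticanonical class.
It also contains the known solutions for spaces with $\mathrm c_1=0$ and for good minimal models.
The main step is to extend vector and bivector fields across degenerate fibres in the absence of a semipositive metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Kodaira problem}

The Kodaira problem asks which compact K\"ahler spaces are limits of projective varieties, in the sense of Definition~\ref{def approx}.
All compact K\"ahler manifolds of dimension at most three are such limits~\cite{Kod63,Lin17}, but from dimension four on there are counterexamples~\cite{Voi04}.
One therefore looks for conditions on the canonical class that guarantee a positive answer.

\subsection{Conditions on the canonical class}

Graf and Schwald~\cite[Thm.~1.2]{GS21} treated klt spaces with $K_X\sim_\Q0$, under the assumption that the locally trivial deformation space of $X$ is smooth.
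Three further results have been obtained since.
\begin{itemize}
\item Bakker, Guenancia and Lehn approximate every klt space with $K_X\equiv0$, with no assumption on its deformation space~\cite[Thm.~B]{BGL22}.
\item Hacon and Wang treat spaces with canonical singularities whose canonical class is pulled back from a projective variety~\cite[Thm.~1.4]{HW26}.
Using abundance, they deduce Peternell's conjecture on minimal models.
\item Matsumura, Wang, Wu and Zhang treat \emph{manifolds} with $-K_X$ nef~\cite[Cor.~1.7]{MWWZ}.
This extends work of Cao~\cite{Cao15}.
\end{itemize}

\subsection{Main results}

We show that one condition, weaker than each of the above, is sufficient.

\begin{thm}[Algebraic approximation] \label{main}
Let $X$ be a normal compact K\"ahler space and $\Delta\ge0$ a $\Q$-divisor such that $(X,\Delta)$ is klt.
Assume that
\[ N := L-(K_X+\Delta) \]
is nef for some semiample $\Q$-line bundle $L$.
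Then $X$ has a locally trivial deformation over a smooth base which is a strong algebraic approximation.
\end{thm}

Taking $L=0$, we may replace ``torsion'' by ``anti-nef'' in the theorem of Graf and Schwald, allow a boundary, and drop the unobstructedness assumption.

\begin{cor}[Nef anticanonical class] \label{cor nef}
If $(X,\Delta)$ is a compact K\"ahler klt pair with $-(K_X+\Delta)$ nef, then $X$ admits a strong locally trivial algebraic approximation.
\end{cor}

The hypothesis of Theorem~\ref{main} imposes no sign on $K_X$.
For example, let $Z\to B$ be the Iitaka fibration of a compact K\"ahler manifold with $K_Z$ semiample, and let $\mathscr E$ be an iterated extension of vector bundles pulled back from $B$.
Then the theorem applies to $\mathbb P(\mathscr E)$.

The deformations are built from vertical tensor fields, which are supplied by our second result.
The contractions with $[\omega]$ in its statement are defined in Section~\ref{sec basic}.

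\begin{thm}[Vertical tensor fields] \label{tensors}
In the situation of Theorem~\ref{main}, let $f\colon X\to B$ be the fibration onto a projective variety defined by $L$, and let $\omega$ be a K\"ahler form on $X$.
Then the following objects exist.
\begin{enumerate}
\item A $\C$-linear sheaf map $\tau\colon R^1f_*\C\to f_*\sT_{X/B}$ whose values commute with each other, such that $\tau(\alpha)\con[\omega]$ is the image of $\alpha$ in $R^1f_*\sO_X$.
\item A finite-dimensional space $\Pi$ of vertical bivector fields on $X$, commuting with each other and with the values of $\tau$, such that $\Pi\con[\omega]^2$ and $\HH^2(X,\sO_X)$ have the same image in $\HH^0(B,R^2f_*\sO_X)$.
\end{enumerate}
\end{thm}

\begin{rem}
In Theorem~\ref{main}, ``klt'' cannot be weakened to ``log canonical''~\cite[Thm.~1.3]{HW26}.
Nor can ``nef'' be replaced by ``effective'', even if $X$ is smooth.
Indeed, let $T$ be a torus with an endomorphism whose characteristic polynomial rules out projectivity, as in~\cite{Voi04}.
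Blow up $T\times T\times\mathbb P^1$ along the two axes, the diagonal and the graph of the endomorphism, placed in four different fibres over $\mathbb P^1$.
Then $\sO_{\mathbb P^1}(k)-K_X$ is effective for $k\gg0$.
The exceptional divisors persist under small deformations, hence so does the endomorphism, and no small deformation is projective.
\end{rem}

We use that $N$ is nef on all of $X$, and not only on the fibres of $f$, in Propositions~\ref{torsion free} and~\ref{V flat} and in the construction of $\Pi$.
We do not know the answer to the following.

\begin{ques}
Does Theorem~\ref{main} still hold if $-(K_X+\Delta)$ is only assumed to be nef relative to a morphism onto a projective variety?
\end{ques}

\subsection{Method of proof}

The argument has three steps.
\begin{itemize}
\item[\textsf{(A)}] The tensors of Theorem~\ref{tensors} yield an algebraic approximation (Section~\ref{sec crit}).
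This step is essentially due to Hacon and Wang~\cite[Sections~3 and~4]{HW26}.
It combines Poisson deformations as in~\cite{Hit12} with twists of the fibration as in~\cite{Kod63,CHL19}.
\item[\textsf{(B)}] On the general fibres of $f$, such tensors exist by the structure theorem of~\cite{MWWZ}.
The vector fields are not unique.
We single out a canonical choice and show that it varies holomorphically (Section~\ref{sec fields}).
\item[\textsf{(C)}] The chosen tensors have no poles along degenerate fibres (Sections~\ref{sec estimate} and~\ref{sec proof}).
\end{itemize}
For $N=0$, Hacon and Wang obtain their tensors from Takegoshi's Lefschetz theorem~\cite{Tak95}.
That theorem needs a semipositive metric.
Such a metric need not exist when $-K_X$ is nef~\cite[Ex.~1.7]{DPS94}, and the Lefschetz theorem is false for nef coefficients~\cite[Section~2.5]{DPS01}.
Our substitute, and the main new ingredient, is the $L^2$ estimate of Theorem~\ref{estimate}.
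It is proved by potential theory on the orbits of the automorphism groups of the fibres.

The results that we use from recent preprints are stated as Theorems~\ref{structure} and~\ref{mmp}.

\section{Basic facts and definitions} \label{sec basic}

\subsection*{Complex spaces and deformations}

A \emph{fibration} is a proper surjective map with connected fibres between normal spaces.
We write $\ddc=\ii\partial\bar\partial$.

\begin{dfn} \label{def approx}
Let $\mathfrak X\to(S,0)$ be a deformation of a compact complex space $X$.
It is \emph{locally trivial} if it is a product over $S$ near every point of $X$.
It is an \emph{algebraic approximation} if the set of $s\in S$ with $X_s$ projective has $0$ in its closure, and a \emph{strong} one if this set is dense near $0$.
\end{dfn}

Semiuniversal locally trivial deformations exist~\cite[Cor.~0.3]{FK87}, and locally trivial deformations have simultaneous resolutions~\cite[Section~2]{BGL22}.

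\subsection*{Polyvector fields and K\"ahler classes}

A polyvector field on a normal space $X$ is a holomorphic polyvector field on $X_\reg$.
By normality it acts on $\sO_X$.
Two such fields \emph{commute} if their Schouten bracket vanishes.
A bivector field $\pi$ with $[\pi,\pi]=0$ defines a Poisson bracket $\{\,,\}_\pi$.
A field is \emph{vertical} for $f\colon X\to B$ if it annihilates $f^{-1}\sO_B$.
We identify a holomorphic vector field with the real vector field that has the same flow.

Let $\omega$ be a K\"ahler form on $X$.
Its local potentials differ by the real parts of holomorphic functions $h_{ij}$, and $h_{ij}+h_{jk}-h_{ik}$ is locally constant.
The cocycle $(\mathrm dh_{ij})$ defines a class $[\omega]\in\HH^1(X,\Omega^1_X)$, and hence a contraction map
\[ \alpha_\omega\colon\HH^1(X,\sT_X)\longrightarrow\HH^2(X,\sO_X). \]
For a vector field $v$ and a bivector field $\pi$ we put
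\[ v\con[\omega]=\big[v(h_{ij})\big]\in\HH^1(X,\sO_X),\qquad
\pi\con[\omega]^2=\big[\pi(\mathrm dh_{ij},\mathrm dh_{jk})\big]\in\HH^2(X,\sO_X). \]
On a manifold these agree with the Dolbeault contractions up to universal nonzero constants, which we ignore.

\subsection*{Structure theory}

The following is \cite[Thm.~1.1, Cor.~1.3 and the discussion preceding it]{MWWZ}, which builds on~\cite[Thm.~A]{BGL22}.

\begin{thm} \label{structure}
Let $(Y,\Delta_Y)$ be a compact K\"ahler klt pair with $-(K_Y+\Delta_Y)$ nef.
Then $Y$ has a finite quasi-\'etale cover of the form
\[ \big((\C^g\times F)/\Lambda\big)\times Z_1\times\dots\times Z_e. \]
Here $F$ is rationally connected.
The lattice $\Lambda\subset\C^g$ acts diagonally, by translations on $\C^g$.
The pullback of $\Delta_Y$ comes from a $\Lambda$-invariant divisor on $F$.
Each $Z_j$ is an irreducible holomorphic symplectic variety or an irreducible Calabi--Yau variety of dimension at least three.
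\end{thm}

A \emph{generalized klt pair} $(X,\Delta+\beta)$ consists of a normal compact K\"ahler space $X$, an $\R$-divisor $\Delta\ge0$ and a nef class $\beta$ on a log resolution $\rho\colon Y\to X$, subject to the following condition.
There is a simple normal crossing divisor $\Delta_Y$ with coefficients $<1$ and $\rho_*\Delta_Y=\Delta$ such that $K_Y+\Delta_Y+\beta$ is the pullback of a Bott--Chern class on $X$.
We call the latter the \emph{adjoint class}.

\begin{thm} \label{mmp}
The following statements hold for compact K\"ahler spaces.
\begin{enumerate}
\item \textup{(\cite{DHY23}, \cite[Section~2]{MWWZ})}
A generalized klt pair has rational singularities and a small projective modification which is strongly $\Q$-factorial.
\item \textup{(\cite{HX26})}
Let $(X,\Gamma)$ be a strongly $\Q$-factorial klt pair.
Every $(K_X+\Gamma)$-negative extremal ray is spanned by a curve $C$ with $-(K_X+\Gamma)\cdot C\le2\dim X$.
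If $K_X+\Gamma$ is not pseudoeffective, then some $(K_X+\Gamma)$-MMP ends with a Mori fibre space, which is a projective morphism of compact K\"ahler spaces.
\item \textup{(\cite{HP24})}
Let $g\colon X\to Z$ be a projective fibration.
If $g^*\gamma$ is the adjoint class of a generalized klt pair on $X$, then $\gamma$ is the adjoint class of a generalized klt pair on $Z$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Mat22}] \label{kollar}
Let $h\colon Y\to B$ be a proper surjection from a connected K\"ahler manifold onto a reduced complex space.
Let $\mathscr F$ be a line bundle on $Y$ with a semipositive singular metric whose multiplier ideal is trivial.
Then all $R^qh_*(K_Y\otimes\mathscr F)$ are torsion-free.
\end{thm}

\subsection*{Automorphism groups}

Let $Y$ be a compact K\"ahler manifold.
By~\cite{Fuj78a,Lie78}, the group $\Aut^\circ(Y)$ is Zariski open in a compact subspace of the Douady space of $Y\times Y$, and it acts meromorphically on $Y$.
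The kernel of $\Aut^\circ(Y)\to\Alb(Y)$ is a linear algebraic group.
Its Lie algebra consists of the vector fields whose contraction with a K\"ahler class vanishes, and each of these has a zero.

\subsection*{Descent of nef classes}

The next lemma is standard in the projective case.

\begin{lem} \label{descent}
Let $q\colon Y\to R$ be a fibration of compact K\"ahler manifolds, and let $\beta$ be a nef class which vanishes on the general fibre.
After replacing $Y$ and $R$ by smooth projective modifications, we have $\beta=q^*\gamma$ with $\gamma$ nef.
\end{lem}

\begin{proof}
We may assume that the fibre dimension $k$ is positive.
By flattening, we may assume that $q$ factors as $Y\to\bar Y\to R$, where the first map is projective and bimeromorphic, the second is equidimensional, and $\beta$ comes from $\bar Y$.

Let $T\in\beta$ be a positive current, and let $\kappa$ be a K\"ahler form on $Y$ giving the fibres volume one.
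Over the locus where $q$ is smooth, the vertical coefficients of $T$ vanish, and by positivity so do the mixed ones.
As $T$ is closed, it coincides there with $q^*q_*(T\wedge\kappa^k)$.
By the support theorem, $\beta=q^*\gamma+[D]$ for a vertical $\R$-divisor $D$.

Changing $\gamma$, we arrange that for each prime divisor $P\subset R$, the largest coefficient of $D$ along a divisor dominating $P$ is zero.
Suppose one of these coefficients is negative.
The fibre over a general point of $P$ is connected, so it has a component $F$ which meets the support of $D$ without being contained in it.
Then $\beta\cdot F\cdot\kappa^{k-1}<0$, which is absurd.
So $D$ is exceptional over $\bar Y$, and $D=0$ by the negativity lemma.
Finally, $\gamma$ is nef because $q^*\gamma$ is~\cite{Pau98}.
\end{proof}

\section{A tensor criterion for algebraic approximability} \label{sec crit}

This section carries out step~\textsf{(A)}.
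We follow the method of~\cite{HW26}, but include the proof because our hypotheses are weaker.

\begin{thm}[Approximation criterion] \label{criterion}
Let $(X,\omega)$ be a compact K\"ahler space with rational singularities, and let $f\colon X\to B$ be a fibration onto a projective variety.
Assume that $\tau$ and $\Pi$ as in Theorem~\ref{tensors} exist.
Then $X$ has a locally trivial deformation over a smooth base which is a strong algebraic approximation.
\end{thm}

\begin{proof}
Let $\rho\colon Y\to X$ be the functorial resolution.
Since the singularities are rational, $R^1\rho_*\C=0$, and $\HH^2(X,\Q)$ is a sub-Hodge structure of $\HH^2(Y,\Q)$ whose complexification contains $\HH^{0,2}(Y)=\HH^2(X,\sO_X)$, see~\cite[Section~2]{BL21}.
In particular, $\HH^2(X,\C)\to\HH^2(X,\sO_X)$ is surjective.

Let $\mathcal K\subset\HH^1(X,\sT_X)$ be spanned by the image of $\HH^1(B,R^1f_*\C)$ under $\tau$ and by the classes of the cocycles $\{h_{ij},-\}_\pi$, for $\pi\in\Pi$.

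\begin{clm} \label{first order}
We have $\alpha_\omega(\mathcal K)+f^*\HH^2(B,\sO_B)=\HH^2(X,\sO_X)$.
\end{clm}

\begin{proof}
The map $\alpha_\omega$ sends the class of $\{h_{ij},-\}_\pi$ to $\pm\pi\con[\omega]^2$.
So it is enough to consider a class $\phi\in\HH^2(X,\sO_X)$ which vanishes in $\HH^0(B,R^2f_*\sO_X)$.
Let $\tilde\phi\in\HH^2(X,\C)$ be its lift of type $(0,2)$.

For every $b\in B$, the pullback of $\tilde\phi$ to a resolution of $Y_b$ has type $(0,2)$ and vanishes in coherent cohomology, so it is zero.
Hence $\tilde\phi|_{Y_b}=0$ by~\cite[Prop.~8.2.7]{Del74}; see~\cite{Fuj80} for mixed Hodge theory in the K\"ahler case.
As $R^1\rho_*\C=0$, we get $\tilde\phi|_{X_b}=0$.
The Leray spectral sequence therefore assigns to $\tilde\phi$ a class $\eta\in\HH^1(B,R^1f_*\C)$.
The classes $\phi$ and $\pm\alpha_\omega(\tau\eta)$ have the same image in $\HH^1(B,R^1f_*\sO_X)$, so their difference comes from $\HH^2(B,\sO_B)$.
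\end{proof}

\begin{clm} \label{unobstructed}
There is a locally trivial deformation $\mathfrak X\to S$ of $X$ over a smooth base, with Kodaira--Spencer image $\mathcal K$, such that $f$ extends to a map $\mathfrak X\to B$.
\end{clm}

\begin{proof}
Put $\mathfrak a=f^{-1}\big(\tau(R^1f_*\C)\big)$.
Choose a finite Stein cover of $X$ so fine that the $h_{ij}$ are defined, the image of $\HH^1(B,R^1f_*\C)$ in $\mathcal K$ is spanned by finitely many $\mathfrak a$-valued cocycles $(v^\lambda_{ij})$, and every class in $\HH^2(X,\sO_X)$ is represented by a locally constant cocycle.
Let $(\pi_\mu)$ be a basis of $\Pi$.
Set $A_k=\C[s_\lambda,t_\mu]/\fm^{k+1}$, where $\fm=(s_\lambda,t_\mu)$.

The bivector field $\sum t_\mu\pi_\mu$ defines a Poisson bracket on $\sO_X\otimes A_k$, which is preserved by $\mathfrak a$ and vanishes modulo $\fm$.
Hence
\[ (\sO_X\otimes A_k)\rtimes(\mathfrak a\otimes\fm A_k) \]
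is a sheaf of nilpotent Lie algebras.
Let $G_k$ be the corresponding sheaf of groups.
It acts on $\sO_X\otimes A_k$ by algebra automorphisms which fix $f^{-1}\sO_B\otimes A_k$ and are trivial modulo $\fm$.
The constants $A_k\subset G_k$ are central and act trivially.

We construct compatible cochains $(g_{ij})$ with values in $G_k$, having $\mathfrak a$-component $\sum s_\lambda v_{ij}^\lambda$, such that $c_{ijl}=g_{ij}g_{jl}g_{il}^{-1}$ takes values in $A_k$.
For $k=0$, take $g_{ij}=h_{ij}$.
Given a solution for $k$, lift it to $G_{k+1}$ with the prescribed $\mathfrak a$-component.
Put $J=\fm^{k+1}A_{k+1}$, and split $A_{k+1}=A_k\oplus J$ as a vector space.
The new $c_{ijl}$ lie in the central subgroup $A_k\oplus(\sO_X\otimes J)$, so they form a $2$-cocycle.
By the choice of the cover, its second component is cohomologous to a locally constant cocycle.
Correcting the lifts by a cochain in $\sO_X\otimes J$ completes the induction.

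Regluing $\sO_X\otimes A_k$ by the $g_{ij}$ gives a formal locally trivial deformation of $X$ with a map to $B$, whose Kodaira--Spencer image is $\mathcal K$.
It is induced by a formal map into the relative Douady space of morphisms from the fibres of the semiuniversal locally trivial deformation to $B$.
By Artin's theorem~\cite{Art68}, some convergent map agrees with this formal map to first order.
\end{proof}

Let $\mathfrak Y\to\mathfrak X$ be the simultaneous resolution.
The group $\HH^2(B,\sO_B)$ maps to the cohomology of a resolution of $B$ through $\mathrm{Gr}_F^0\,\HH^2(B,\C)$~\cite{DB81}.
So every element of $f^*\HH^2(B,\sO_B)$ is the $(0,2)$-part of a class in $f^*\HH^2(B,\R)$.
Consider the equation
\begin{equation} \label{period}
(\lambda-f^*\gamma)^{0,2}=0\ \text{ on }Y_s,\qquad s\in S,\ \gamma\in\HH^2(B,\R),\ \lambda\in\HH^2(Y,\R).
\end{equation}
Let $\kappa$ be a K\"ahler class on $Y$ close to $\rho^*\omega$.
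At $(s,\gamma,\lambda)=(0,0,\kappa)$, the derivative of the left-hand side in $s$ is, up to sign, the contraction of the Kodaira--Spencer class with $\kappa$.
By Claims~\ref{first order} and~\ref{unobstructed}, the derivative in $(s,\gamma)$ is surjective.
It remains surjective at $(s_0,0,\kappa_0)$, for $s_0$ near $0$ and $\kappa_0$ a K\"ahler class on $Y_{s_0}$ near $\kappa$.
By the implicit function theorem, for a dense set of $s$ there is a solution of~\eqref{period} with $\lambda$ rational and $\kappa'=\lambda-f^*\gamma$ K\"ahler on $Y_s$.

Fix such a solution.
Let $f'\colon Y'\to B'$ be a model of $Y_s\to B$ with $Y'$ K\"ahler and $B'$ smooth projective, and pull all classes back.
Let $d$ be the fibre dimension and $v\in\Q_{>0}$ the degree of $\lambda^d$ on a fibre.
Then $f'_*(\lambda^{d+1})=f'_*(\kappa'^{\,d+1})+(d+1)v\gamma$, so that
\[ \lambda-\frac{f'^*f'_*(\lambda^{d+1})}{(d+1)v}=\kappa'-\frac{f'^*f'_*(\kappa'^{\,d+1})}{(d+1)v}. \]
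This class is rational and of type $(1,1)$.
It becomes nef and big after adding the pullback of a sufficiently ample class on $B'$.
Thus $X_s$ is Moishezon.
It has rational singularities, and it is K\"ahler for $s$ near $0$~\cite[Thm.~6.3]{Bin83}.
By~\cite[Thm.~1.6]{Nam02} it is projective.
\end{proof}

\section{Torsion-freeness of higher direct images}

The following result lets us check the cohomological identities in Theorem~\ref{tensors} over a dense open subset of $B$.
It applies there with $\beta=N$.

\begin{prp} \label{torsion free}
Let $(X,\Delta+\beta)$ be a generalized klt pair, and let $f\colon X\to B$ be a fibration onto a projective variety.
If the adjoint class is the pullback of a $\Q$-line bundle on $B$, then all $R^qf_*\sO_X$ are torsion-free.
\end{prp}

\begin{proof}
We argue by induction on $n=\dim X$.
The sheaves in question do not change under bimeromorphic maps over $B$ between spaces with rational singularities.
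By Theorem~\ref{mmp}(1), we may assume that $X$ is strongly $\Q$-factorial.
Let $\rho\colon Y\to X$ be a log resolution carrying $\beta$, let $d$ be the fibre dimension of $f$, and let $A$ be very ample on $B$.

\emph{Case 1: $\beta$ is nonzero on a general fibre $Y_b$.}
If $\omega$ is K\"ahler on $X$, then $\rho^*\omega$ is nef and big on $Y_b$, so $\beta\cdot\rho^*\omega^{d-1}\cdot Y_b>0$.
Hence $K_X\cdot\omega^{d-1}\cdot X_b<0$.
Let $2\Gamma$ be the pullback of a general member of $|(4n+2)A|$.
Then $(X,\Gamma)$ is klt and $K_X+\Gamma$ is not pseudoeffective.
Theorem~\ref{mmp}(2) gives an MMP $X\dashrightarrow X'$ ending with a Mori fibre space $g\colon X'\to Z$.

By the length bound, all the contracted rays are $f^*A$-trivial.
So all maps are defined over $B$, and the MMP is crepant for the generalized pair.
By Theorem~\ref{mmp}(3), the fibration $Z\to B$ satisfies our hypothesis.
Since $Rg_*\sO_{X'}=\sO_Z$ by relative Kawamata--Viehweg vanishing, we conclude by induction.

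\emph{Case 2: $\beta$ vanishes on $Y_b$.}
By Lemma~\ref{descent}, we may assume that $Y\to B$ factors through a map $q\colon Y\to R$ to a projective resolution of $B$, and that $\beta=q^*\gamma$ with $\gamma$ nef.
Write $\Delta_Y=\Gamma-E$, where $\Gamma$ has coefficients in $[0,1)$ and $E\ge0$ is integral and $\rho$-exceptional.
On $R$, the pullback of $A$ is $\Q$-linearly equivalent to an ample divisor plus an effective divisor $G$.
For $0<\eps\ll1$ and $m\gg0$, the class of
\[ \mathscr F=E-K_Y+m(f\rho)^*A \]
is therefore the sum of the klt boundary $\Gamma+\eps q^*G$ and a smooth semipositive form.
Theorem~\ref{kollar} for $\rho$ gives $R\rho_*\sO_Y(E)=\sO_X$.
The same theorem for $f\rho$ then gives the assertion.
\end{proof}

\section{Canonical vector fields on the general fibres} \label{sec fields}

We turn to step~\textsf{(B)}.
From now on, $(X,\Delta)$, $N$, $f$ and $\omega$ are as in Theorem~\ref{tensors}.

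\begin{ntn} \label{setting}
A finite cover $\nu\colon X'\to X$ by a connected normal space is \emph{admissible} if it is \'etale over $X_\reg\cap f^{-1}(U)$ for some dense Zariski open $U\subset B$.
Fix such a cover, possibly the identity, and let $X'\to B'\to B$ be the Stein factorization.
Let $M\to X'$ be the functorial log resolution of the pulled back pair~\cite{Kol07}, and let $\kappa$ be a K\"ahler form on $M$.
Write $K_M+\Delta_M$ for the pullback of $K_X+\Delta$.
The coefficients of $\Delta_M$ are $<1$.
Let $D$ be the union of its support and the exceptional divisors.

We denote by $B^\circ\subset B'$ a smooth dense Zariski open set, which we shrink whenever convenient.
For $b\in B^\circ$, let $G_b=\Aut^\circ(M_b,D_b)$, and let $C_b$ be the identity component of its centre, with Lie algebra $\fc_b$.
These groups also act on $X'_b$, by Blanchard's lemma.
\end{ntn}

\begin{lem}
The homomorphism $C_b\to\Alb(M_b)$ is surjective.
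\end{lem}

\begin{proof}
The fibre $X'_b$, with its boundary, satisfies the assumptions of Theorem~\ref{structure}.
On the cover given there, a nonzero $1$-form from $M_b$ comes from $\C^g/\Lambda$, so it pairs nontrivially with some translation field.
The trace of that field is a vector field on $X'_b$, tangent to the boundary, which still pairs nontrivially with the form.
For general $b$ it extends to a vertical field near $X'_b$ tangent to the boundary, and this lifts to $M$ by functoriality.
So $G_b\to\Alb(M_b)$ is surjective.

We conclude as in Rosenlicht's theorem on algebraic groups.
The kernel $G'$ of this map is linear algebraic.
Under the adjoint representation, the compact torus $G_b/G'$ maps to the quotient of the normalizer of $\mathrm{Ad}(G')$ by $\mathrm{Ad}(G')$.
This quotient is affine, so the map is trivial.
Thus $G_b$ is generated by $G'$ and the centre.
\end{proof}

The identity component of the kernel of $C_b\to\Alb(M_b)$ is a product $H_b\times U_b$ of an algebraic torus and a vector group.
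Its Lie algebra is
\[ \fl_b=\fh_b\oplus\ii\fh_b\oplus\fu_b, \]
where $\fh_b$ belongs to the compact torus in $H_b$.
Let $W_{\Z,b}=\HH_1(C_b,\Z)\subset\fc_b$ be the kernel of the exponential map, and let $W_b$ be its real span.
Then $\exp W_b$ is a compact torus, $W_b/\fh_b=\HH_1(M_b,\R)$, and $\fc_b=W_b\oplus\ii\fh_b\oplus\fu_b$.
It follows that
\[ V_b:=\{\xi\in W_b\mid\ii\xi\in W_b\oplus\fu_b\} \]
satisfies
\begin{equation} \label{V}
W_b=V_b\oplus\fh_b,\qquad V_b\cong\HH_1(M_b,\R),\qquad \ii V_b\subset V_b\oplus\fu_b.
\end{equation}
The elements of $V_b$ are our canonical vector fields.

An \emph{arc} is a holomorphic map $\D\to B'$ from a disc which sends $\D^*$ into $B^\circ$.
We write $M_t$ for the fibre over the image of $t\in\D^*$.

\begin{lem} \label{growth}
The groups $W_{\Z,b}$ form a local system on $B^\circ$, whose sections are holomorphic vertical vector fields on $M$.
Along any arc, each flat section $\xi$ satisfies $\sup_{M_t}|\xi|_\kappa=O(|t|^{-C})$ on sectors, for some $C$.
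\end{lem}

\begin{proof}
The $\fc_b$ are the general fibres of the centre of a coherent sheaf of Lie algebras on $B'$.
Choose a rational frame $(v_j)$ of this sheaf.
By compactness of the components of the relative Douady space~\cite{Fuj78b}, the $C_b$ are the general fibres of a Zariski open subset of a compact space $\bar C$ over $B'$.
They therefore form a topological fibre bundle over $B^\circ$.
The $v_j$ induce meromorphic vector fields on $\bar C$, so the dual relative $1$-forms are meromorphic.
The coordinates of $\xi$ in the frame $(v_j)$ are the periods of these forms over a locally constant family of loops.
They are holomorphic.

The bound is the usual regularity of periods.
Pull $\bar C$ back to the arc, resolve so that the boundary and the central fibre have normal crossings, and lift $t\partial_t$ to a smooth logarithmic vector field.
By Gronwall's inequality, a loop transported by its flow has length $O(|t|^{-C})$ and stays at distance at least a constant times $|t|^C$ from the polar set.
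\end{proof}

The subspaces $\fh_b$ form a local subsystem $\fh\subset W$.
The $\fl_b$ come from a coherent sheaf, namely the kernel of contraction with $[\kappa]$.
So the closure $Z\subset M$ of their common zero locus is analytic, and we may assume that all its components dominate $B'$.

Choose $m>0$ such that $\sL=m(K_M+\Delta_M)$ is a line bundle.
The group $C_b$ acts naturally on $\sL|_{M_b}$.
For $x\in Z_b$, the algebra $\fl_b$ acts on $\sL_x$ by a linear form $\ii\chi_x$.
This is the derivative of an algebraic character.
Hence $\chi_x$ vanishes on $\fu_b$ and takes values in $2\pi\Z$ on $\fh_b\cap W_{\Z,b}$.
It depends holomorphically on $x$, so its restriction to $\fh$ is locally constant on $Z$.

\begin{lem} \label{weights}
The forms $\chi_x$, for $x\in Z_b$, span the dual of $\fh_b$.
Consequently $\fh$ has finite monodromy, and the spaces $\fu_b=\bigcap_x\ker\chi_x$ form a holomorphic bundle over $B^\circ$.
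\end{lem}

\begin{proof}
Let $0\ne h\in\fh_b\cap W_{\Z,b}$.
The $\C^*$-action generated by $h$ has a fixed component whose normal weights are all positive, namely an extremal set of its moment map.
By Borel's fixed point theorem, this component contains a point $x\in Z_b$.
Choose coordinates at $x$ in which the action is diagonal, with weights $w_j\ge0$, and $\Delta_M=\sum d_j\{z_j=0\}$.
The weight on $\sL_x$ is $\pm m\sum(1-d_j)w_j$.
It is nonzero because all $d_j<1$.
As the $\chi_x|_{\fh_b}/2\pi$ are finitely many rational forms, the lemma follows.
\end{proof}

\begin{prp} \label{V flat}
The subspaces $V_b$ form a local subsystem $V\subset W$.
\end{prp}

\begin{proof}
Let $p_b\colon W_b\to\fh_b$ be the projection with kernel $V_b$.
It depends smoothly on $b$.
Let $\xi$ be a flat section of $W$ over a small open set $U\subset B^\circ$.
Let $Z'$ be a connected component of the part of $Z_\reg$ over $U$, with weight $\chi$.
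By Lemma~\ref{weights}, it suffices to show that the real function $a(b)=\chi(p_b\xi)$ is constant.

The pullback of $N$ to a resolution of the compact space $Z$ is nef, hence pseudoeffective.
Since $\sL\cong-mN$ over $U$ for sufficiently divisible $m$, we obtain a plurisubharmonic function $\varphi\not\equiv-\infty$ on the complement of the zero section in $\sL|_{Z'}$, with $\varphi(cy)=\varphi(y)+\log|c|$.
The group $U_b$ acts trivially on $\sL|_{Z_b}$.
By~\eqref{V}, the orbits of $\exp(\C V_b)$ there are contained in the compact orbits of $\exp W_b$.
So $\varphi$ is constant on them, by Liouville's theorem.
Therefore
\[ \varphi\big(\exp(s\xi)\,y\big)=\varphi(y)-a(b)\im s\qquad(s\in\C,\ y\text{ over }b). \]
The left-hand side is plurisubharmonic in $(s,y)$.
The $s\bar s$-entry of its Levi form vanishes, hence so do the mixed entries.
This says that $\bar\partial a=0$.
\end{proof}

Let $\eta$ be a closed $2$-form on $M$, and let $\bar\eta$ be the average of $\eta|_{M_b}$ over $\exp W_b$.
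For $\xi,\xi'\in W_b$, consider
\begin{equation} \label{kunneth}
[\iota_\xi\bar\eta]\in\HH^1(M_b)\qquad\text{and the constant}\qquad\bar\eta(\xi,\xi').
\end{equation}
These are given by K\"unneth components of the pullback of $[\eta]$ under the action $C_b\times M_b\to M_b$.
So they depend only on $[\eta]$, and they define maps of local systems.
Both vanish for $[\eta]=\mathrm c_1(N)$, because the action lifts to $\sL|_{M_b}$.

\begin{lem} \label{tau}
There is an isomorphism of local systems $\tau\colon\HH^1(M_b,\R)\to V_b$ whose $\C$-linear extension $\HH^1(M_b,\C)\to\fc_b$ satisfies $\tau(\alpha)\con[\omega]=\alpha^{0,1}$.
The fields $\tau(\alpha)$ commute with every polyvector field on $X'_b$.
\end{lem}

\begin{proof}
Let $d=\dim M_b$, and let $\alpha$ be a closed invariant $1$-form.
Contracting $\alpha\wedge\bar\omega^d=0$ with $\xi\in V_b$ gives
\[ \alpha(\xi)\int_{M_b}\bar\omega^d=d\int_{M_b}\alpha\wedge\iota_\xi\bar\omega\wedge\bar\omega^{d-1}. \]
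Hence $\xi\mapsto[\iota_\xi\bar\omega]$ is injective on $V_b$, and bijective by~\eqref{V}.
Let $\tau$ be its inverse.

On the finite-dimensional space of polyvector fields on $X'_b$, the elements of $W_b$ act semisimply with imaginary eigenvalues, and those of $\fu_b$ act nilpotently.
All these operators commute.
By~\eqref{V}, the eigenvalues of $\xi\in V_b$ are both real and imaginary, so $\xi$ acts as zero.
\end{proof}

We will also need a uniform bound for the orbits of the linear part.

\begin{lem} \label{area}
The $\kappa$-area of the map $\C\to M_b$, $s\mapsto\exp(su)x$, is bounded independently of $b\in B^\circ$, $u\in\fu_b$ and $x\in M_b$.
If $h$ is a fixed multivalued section of $\fh\cap W_\Z$, the same holds for the maps $\C/\Z\to M_b$, $s\mapsto\exp(sh)x$.
\end{lem}

\begin{proof}
All these maps extend to $\mathbb P^1$.
The triples $(b,u,x)$ form a connected manifold.
Consider those for which $u(x)=0$, or $x$ lies on a $u$-invariant $1$-cycle in $M_b$ of degree at most $C$.
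They form an analytic subset, because cycles of bounded degree are parametrized by a compact space~\cite{Lie78}.
By Baire's theorem, this subset is everything for some $C$.
Nonconstant orbits of the additive group are free, so the first assertion follows.

For the second one, take $h$ primitive and argue in the same way on a finite cover of $B^\circ$ where $h$ is single-valued.
The general orbit is free, and the area is lower semicontinuous in $x$.
\end{proof}

\section{An $L^2$ estimate near degenerate fibres} \label{sec estimate}

This section contains the core of step~\textsf{(C)}.
We keep Notation~\ref{setting}.

A smooth metric on $K_X+\Delta$ defines a volume form $\mu$ on $X_\reg$ with poles along $\Delta$.
It has finite mass because the pair is klt.
Its pullback to $M$ induces a finite measure $\mu_b$ on $M_b$, well-defined up to a constant factor.
There is a smooth form $\theta$ on $M$, representing $N$, whose restriction to $M_b\setminus D_b$ is the Ricci form of $\mu_b$.
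(We absorb the factor $2\pi$ into the Chern class.)

\begin{thm} \label{estimate}
Fix an arc, and let $\xi_1,\dots,\xi_k$ be single-valued flat sections of $V\otimes\C$ over $\D^*$.
Put $\ell=-\log|t|$.
Then, as $t\to0$,
\[ \int_{M_t}|\xi_1\wedge\dots\wedge\xi_k|_\kappa^2\,\mathrm d\mu_t\le e^{o(\ell)}\,\mu_t(M_t). \]
\end{thm}

The proof shows that the orbits of the fields $\xi_j$ have bounded area on average, and that nefness forces $\mu_t$ to be almost Ricci-flat along them.

\subsection{Setup}

After a ramified base change of the arc, the monodromy is unipotent on $V$ and trivial on $\fh$.
Let $V^\inv\subset V$ be the invariant part.
We use the nilpotent orbit theorem in weight one~\cite{Sch73} in the following form.
There are $0\le r\le g$ and a real flat basis $e_1,\dots,e_g,e'_1,\dots,e'_g$ of $V$ such that $V^\inv$ is spanned by all these vectors except $e'_1,\dots,e'_r$.
Moreover, $e'_j=\sum_i\Omega_{ij}(t)e_i$ in the Lie algebra of $\Alb(M_t)$, where
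\[ \Omega(t)=\frac{\log t}{2\pi\ii}\begin{pmatrix}Q&0\\0&0\end{pmatrix}+\Omega_0(t). \]
Here $Q$ is real and positive definite of size $r$, the matrix $\Omega_0$ is holomorphic on $\D$, and the lower right block of $\im\Omega_0(0)$ is positive definite.
The subspace $V^\inv\oplus\fh\subset W$ is rational.
After a real change of basis, we may thus assume that $e'_1,\dots,e'_r\in W_\Z+V^\inv+\fh$.

Fix the branch $0\le\arg t<2\pi$ and put
\[ y_j=\sum_i\im\Omega_{ij}\,e_i\in V^\inv,\qquad c_j=e'_j-\sum_i\re\Omega_{ij}\,e_i,\qquad u_j=c_j-\ii y_j. \]
By~\eqref{V}, the vector field $u_j$ lies in $\fu_t$.
In the flat basis, $c_j=O(1)$ and $y_j=O(\ell)$.
As $t\to0$, the vectors
\begin{equation} \label{basis}
y_j/\ell\quad(j\le r),\qquad y_j,\ c_j\quad(j>r)
\end{equation}
converge to a basis of $V^\inv$.

Scale $\kappa$ so that $-\kappa/2\le\theta\le\kappa/2$.
Since $N$ is nef, for each $0<\eps\le1$ there is a K\"ahler form
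\[ \eta=\eta_\eps=\theta+\eps\kappa+\ddc w_\eps \]
on $M$, with $w_\eps$ smooth and $w_1=0$.
The bounds of Lemma~\ref{area} hold for $\eta$, uniformly in $\eps$, because they are cohomological.

\emph{Convention.}
The letter $C$ denotes constants independent of $t$, of $x\in M_t$, of $\eps$, and of the parameters $n$, $R$, $\varrho$ below.
Inequalities are asserted for $|t|\le t_0$, where $t_0$ may depend on $\eps$ and $n$.

\subsection{Oscillation of potentials}

Let $P\subset V^\inv\oplus\fh$ be a rational subspace of dimension $p>0$.
For $x\in M_t$, consider the holomorphic map
\[ o_x\colon P\otimes\C\longrightarrow M_t,\qquad z\longmapsto\exp(z)x. \]
It is periodic under $P_\Z=P\cap W_\Z$.
Fix a euclidean norm on $P$ for which some fundamental domain of $P_\Z$ lies in the ball of radius $1/2$.
Put
\[ \Theta(\varrho)=\sup_{x\in M_t}\ \varrho^{2-2p}\int_{|z|<\varrho}o_x^*\eta\wedge(\ddc|z|^2)^{p-1}. \]
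This is finite for each $t$, and nondecreasing in $\varrho$ by Lelong's theorem.

Let $\eta^P$ be the average of $\eta|_{M_t}$ over the compact torus $\exp P$.
Write $\eta|_{M_t}=\eta^P+\ddc\psi$, where $\psi$ has mean zero on every orbit of this torus.
We denote the supremum norm on $M_t$ by $\|\cdot\|$.

\begin{lem} \label{potential}
For $0<\varrho\le1$ we have $\|\psi\|\le C\big(1+\Theta(\varrho)\,\ell+\Theta(1)\,|\log\varrho|\big)$.
\end{lem}

\begin{proof}
Let $A\psi(x)$ be the mean of $\psi\circ o_x$ over the unit ball.
The ball contains the set where $\re z$ lies in the fundamental domain and $|\im z|<1/2$.
The integral of $\psi\circ o_x$ over this set is zero.
So $\|A\psi\|\le(1-c)\|\psi\|$ for a fixed $c>0$.
The form $o_x^*\eta^P$ is an average of forms $o_{x'}^*\eta$.
Jensen's formula therefore gives
\[ c\|\psi\|\le\|A\psi-\psi\|\le C\int_0^1\Theta(s)\,\frac{\mathrm ds}s. \]
By Lemma~\ref{growth}, we have $\Theta(s)\le|t|^{-2C}s^2$.
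Now split the integral at $s=|t|^C$ and $s=\varrho$.
\end{proof}

For $a\in C_t$, let $S(a)$ be the oscillation on $M_t$ of a potential of $a^*\eta-\eta$.
Clearly $S(aa')\le S(a)+S(a')$, and $S\le4\|\psi\|$ on $\exp P$.

\begin{lem} \label{linear part}
We have $S\le C\ell$ on $\exp\fh$.
Furthermore, $S(\exp(nu_j))\le C\ell$ for every integer $n$ and every $j$.
\end{lem}

\begin{proof}
For $P=\fh$, Lemma~\ref{area} and Fubini's theorem give $\Theta(1)\le C$.
The first assertion follows from Lemma~\ref{potential}.

Put $u=nu_j$.
Since $u\in\fl_t$, there is a complex-valued function $h$ on $M_t$ with $\iota_{u^{1,0}}\eta=\ii\bar\partial h$.
Set $h_x(s)=h(\exp(su)x)$.
A potential of $\exp(u)^*\eta-\eta$ is $x\mapsto2\re\int_0^1h_x(s)\,\mathrm ds$.
The function $\sigma_x=\partial h_x/\partial\bar s\ge0$ is the area density of the orbit of $x$.
By Lemmas~\ref{area} and~\ref{growth}, it satisfies $\int_\C\sigma_x\le C$ and $\sigma_x\le|t|^{-C}$.
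Let $x_\infty$ be the limit point of the orbit, which is a zero of $u$.
Cauchy's formula reads
\[ h_x(s)=h(x_\infty)+\frac1\pi\int_\C\frac{\sigma_x(s')}{s-s'}. \]

We claim that $h(x_\infty)$ is independent of $x$; this is akin to Horrocks' theorem that the fixed locus of an additive group is connected.
By the formula, the mean of $h_x$ over $|s|<R$ equals $h(x_\infty)+O(1/R)$, uniformly in $x$.
So $h(x_\infty)$ is continuous in $x$.
It takes only finitely many values, because $h$ is holomorphic along the compact zero locus of $u$.
This proves the claim.

Up to a constant, our potential is therefore $\frac2\pi\int_\C\sigma_x(s')\log|1-1/s'|$.
The two bounds on $\sigma_x$ show that its absolute value is at most $C\ell$.
\end{proof}

\subsection{Bounding the mass of the orbits}

From now on, $P$ is the smallest rational subspace of $W$ containing $V^\inv$.
We may assume that it is nonzero.
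Then $P=V^\inv\oplus(P\cap\fh)$, and $V^\inv+P_\Z$ is dense in $P$.

The form $o_x^*\eta^P$ is closed, semipositive and invariant under real translations.
Hence the skew part of its coefficient matrix is constant, and the symmetric part is the Hessian of a convex function $F_x$ of $y=\im z$.
We normalize it by
\[ F_x(0)=0,\qquad\nabla F_x(0)=0,\qquad\partial_\xi^2F_x(y)=\eta^P(\xi,\ii\xi)\big(\exp(\ii y)x\big)\quad(\xi\in P). \]
By~\eqref{kunneth}, the skew part is given by $\eps E$, where $E(\xi,\xi')=\bar\kappa(\xi,\xi')$ is a flat form on $W$.
Translating the variable $y$ amounts to changing $x$.
So the estimates below hold for all translates of $F_x$.

\begin{lem} \label{three directions}
For fixed $h\in P_\Z\cap\fh$, for $R\ge1$ and for integers $n\ge1$, we have
\begin{align}
\int_\R\partial_h^2F_x(sh)\,\mathrm ds&\le C, \label{dir h}\\
\int_{s^2+s'^2<R^2}(\partial_{c_j}^2+\partial_{y_j}^2)F_x(sc_j+s'y_j)\,\mathrm ds\,\mathrm ds'&\le C(1+\eps R^2)&&(j>r), \label{dir ab}\\
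\int_{-1}^1\partial_{y_j/\ell}^2F_x(sy_j/\ell)\,\mathrm ds&\le C\eps n+C\,\frac{1+\Theta(1)}n&&(j\le r). \label{dir tor}
\end{align}
\end{lem}

\begin{proof}
The integral in~\eqref{dir h} is the $\eta^P$-area of an orbit of $h$.
The $\eta^P$-area density of the orbit of $u_j$ differs from the integrand in~\eqref{dir ab} by $\pm2\eps E(c_j,y_j)$, which is $O(\eps)$ for $j>r$.
So both bounds follow from Lemma~\ref{area}.

Let $j\le r$, and put $\xi=ny_j$ and $a=\exp(\ii\xi)$.
We have $\ii\xi=nc_j-nu_j$ with $nc_j\in W_\Z+V^\inv+\fh$.
Thus $a\in\exp(P)\exp(\fh)\exp(-nu_j)$, and Lemma~\ref{linear part} gives
\begin{equation} \label{S bound}
S(a)\le4\|\psi\|+C\ell.
\end{equation}
Write $\iota_\xi\eta^P=\alpha+\mathrm d\phi$, where $\alpha$ is the real part of a holomorphic $1$-form and $\phi$ is a function.
The function $\alpha(\ii\xi)$ is constant.
Since $\alpha$ vanishes on $\fu_t$, its value is $\eps n^2E(y_j,c_j)\le C\eps n^2\ell$.
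By Cartan's formula,
\[ a^*\eta^P-\eta^P=2\ddc\Phi,\qquad\Phi(x)=\int_0^1\phi\big(\exp(\ii s\xi)x\big)\,\mathrm ds. \]
So the oscillation of $\Phi$ is at most $S(a)+4\|\psi\|$.
Now integrate the identity $\eta^P(\xi,\ii\xi)=\alpha(\ii\xi)+\mathrm d\phi(\ii\xi)$ by parts along the flow of $\ii\xi$.
Using~\eqref{S bound} and Lemma~\ref{potential} with $\varrho=1$, we get
\[ \int_{-1}^1(1-|s|)\,\partial_\xi^2F_x(s\xi)\,\mathrm ds=\alpha(\ii\xi)+\Phi(x)-\Phi(a^{-1}x)\le C\eps n^2\ell+C\big(1+\Theta(1)\big)\ell. \]
Since $\xi=n\ell\cdot(y_j/\ell)$, the left-hand side is at least $n\ell/2$ times the integral in~\eqref{dir tor}.
\end{proof}

\begin{lem} \label{small}
We have $\Theta(1)\le C$.
Moreover, for every $\delta>0$ there are $\varrho,\eps_0>0$ such that $\limsup_{t\to0}\Theta(\varrho)\le\delta$ whenever $\eps\le\eps_0$.
\end{lem}

\begin{proof}
The forms $o_x^*\eta$ and $o_x^*\eta^P$ have the same mass on the tube $\{|\im z|<1\}/P_\Z$.
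Hence $\Theta(1)$ is at most $C$ times the largest mass of the Laplacian of $F_x$ on the unit ball.
The vectors~\eqref{basis}, together with a basis of $P_\Z\cap\fh$, converge to a basis of $P$.
Lemma~\ref{three directions} and Fubini's theorem thus give
\[ \Theta(1)\le Cn+C\,\Theta(1)/n. \]
Taking for $n$ a fixed large integer proves the first assertion.

Suppose that the second one fails.
Then there are sequences $\varrho_i\to0$, $\eps_i\to0$, $t_i\to0$ and points $x_i\in M_{t_i}$ such that the mass ratio of $T_i=o_{x_i}^*\eta_{\eps_i}$ on the ball of radius $\varrho_i$ exceeds $\delta$.
We can take $t_i$ so small that~\eqref{dir tor} holds with $n=\lceil\eps_i^{-1/2}\rceil$.
By the first assertion, the $T_i$ have locally uniformly bounded mass.
Passing to a subsequence, they converge to a $P_\Z$-periodic closed positive current $T$, and the convex functions $F_{x_i}$ converge locally uniformly to a convex function $F$.
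By monotonicity, $T$ has Lelong number at least $\delta$ at the origin.
The average $\bar T$ of $T$ over $P/P_\Z$ is a constant multiple of $\ddc F(\im z)$.

By~\eqref{dir tor}, the function $F$ is affine on all lines parallel to $\lim y_j/\ell$, for $j\le r$.
For $j>r$, restrict $F$ to a plane parallel to the limits of $c_j$ and $y_j$.
By~\eqref{dir ab}, the Laplacian of the restriction has finite total mass, so its circle means grow at most logarithmically.
A convex function with this property is affine.

It follows that $\bar T(\xi,\bar\xi)=0$ for all $\xi$ in a basis of $V^\inv$.
By positivity, $T(\xi,\bar\xi)=0$, and then the contraction of $T$ with $\xi$ vanishes.
As $T$ is closed, it is invariant under translation by $V^\inv$, hence by the closure $P$ of $V^\inv+P_\Z$.
Thus $T=\bar T$ has a continuous potential.
This contradicts the positivity of its Lelong number.
\end{proof}

\subsection{Proof of Theorem~\ref{estimate}}

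A normalized convex function is bounded on the unit ball by a constant times the mass of its Laplacian on the ball of radius two.
So $F_x\le C$ on the unit ball, and $o_x^*\eta$ has a potential there of absolute value at most $\|\psi\|+C$.
We have $\kappa\le2\eta_1$, so the same reasoning and Lemma~\ref{potential} apply to $\kappa$.
They show that $o_x^*\kappa$ has a potential of size $O(\ell)$ on the unit ball.

Now write $\theta=\eta_\eps-\eps\kappa-\ddc w_\eps$, apply Lemmas~\ref{potential} and~\ref{small}, and let $\delta$ and $\eps$ tend to zero.
We find that $o_x^*\theta$ has a potential of size $o(\ell)$ on the unit ball, uniformly in $x$.

For $x\in M_t\setminus D$, let $J_x(z)$ be the value at $x$ of the density $\exp(z)^*\mu_t/\mu_t$.
Then $\ddc\log J_x=-o_x^*\theta$, so $\log J_x$ differs from a pluriharmonic function by $o(\ell)$.
The exponential of a pluriharmonic function is subharmonic.
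Therefore
\[ \sup_{|z|<1/2}J_x\le e^{o(\ell)}\int_{|z|<1}J_x. \]
Put $\Xi=|\xi_1\wedge\dots\wedge\xi_k|^2_\kappa$.
We may assume $k\le p$.
The function $\Xi\circ o_x$ is dominated by $C$ times the density of $(o_x^*\kappa)^k\wedge(\ddc|z|^2)^{p-k}$.
By the Chern--Levine--Nirenberg inequality, $\int_{|z|<1/2}\Xi\circ o_x\le C\ell^k$.
Finally, we average the change of variables formula over $z$:
\begin{align*}
\int_{M_t}\Xi\,\mathrm d\mu_t&=C\int_{M_t}\Big(\int_{|z|<1/2}(\Xi\circ o_x)\,J_x\Big)\,\mathrm d\mu_t(x)\\
&\le e^{o(\ell)}\int_{|z|<1}\int_{M_t}J_x(z)\,\mathrm d\mu_t(x)=e^{o(\ell)}\mu_t(M_t).
\end{align*}
This is the required estimate. \qed

\section{Construction of the global tensor fields} \label{sec proof}

\subsection{Extension across vertical divisors}

Let $\nu\colon X'\to X$ be admissible.
A polyvector field on $X'$ has a trace on $X$, defined where $\nu$ is \'etale.
This trace is denoted by $\tr$.

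\begin{lem} \label{extension}
Let $U\subset B$ be open, and let $\xi$ be a flat section of $\bigwedge^kV\otimes\C$ over the preimage of $U$ in $B^\circ$, viewed as a $k$-vector field.
Assume that along every arc over $U$, after a ramified base change, $\xi$ lies in $\bigwedge^kV^\inv\otimes\C$.
Then $\tr\xi$ extends to a vertical $k$-vector field on $f^{-1}(U)$.
\end{lem}

\begin{proof}
By normality, it suffices to extend $\tr\xi$ across a general point of a vertical prime divisor $E\subset X$.
By flattening, $E$ dominates a divisor on some smooth modification of $B$.
In suitable coordinates $(t,s)$ on the latter, $X$ maps to it near our point by
\[ (t,s)=(x_1^e,x_2,\dots,x_m),\qquad E=\{x_1=0\}. \]
We may assume that the points with $t\ne0$ have all their preimages in $B^\circ$.

Since $(X,\Delta)$ is klt, $|t|^{-\delta}\mu$ has finite mass over a small coordinate polydisc for some $\delta>0$.
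By Fubini's theorem, the same holds over almost every disc $\{s=\mathrm{const}\}$.
After a ramified base change, such a disc lifts to finitely many arcs in $B'$.
We apply Theorem~\ref{estimate} to each of them and integrate over $t$.
As $\kappa$ dominates a multiple of the pullback of $\omega$, we see that $\tr\xi$ is square integrable on almost every slice $\{s=\mathrm{const}\}$, with respect to the measure induced by $\mu$.
Because $\Delta\ge0$, this measure locally dominates a multiple of Lebesgue measure.
So all negative Laurent coefficients of $\tr\xi$ in $x_1$ vanish.
\end{proof}

\subsection{Spreading out the decomposition of a fibre}

\begin{lem} \label{spread}
There are an admissible cover $X'\to X$, a non-meagre subset $\Sigma\subset B^\circ$ and meromorphic fibrations $q_j\colon X'\dashrightarrow R_j$ over $B'$, for $1\le j\le e$, with the following property.
For every $b\in\Sigma$, the fibre $X'_b$ is itself a product as in Theorem~\ref{structure}, and $q_j$ restricts to the projection with fibre $Z_j$.
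\end{lem}

\begin{proof}
Choose a dense Zariski open $U\subset B$ which is an iterated fibration in affine curves, and over which $X_\reg$ is a topological fibre bundle with fibres $X_{b,\reg}$.
The fundamental group of its total space is an extension of $\pi_1(U)$ by the finitely generated group $\Gamma=\pi_1(X_{b,\reg})$.
As an iterated extension of finitely generated free groups, $\pi_1(U)$ is good~\cite[I, Section~2.6]{Ser97}.
So every finite index subgroup of $\Gamma$ is cut out by a finite index subgroup of the extension.
The corresponding covers extend to admissible covers by the Grauert--Remmert theorem.
There are countably many of them, and every quasi-\'etale cover of every $X_b$, $b\in U$, occurs among their fibres.
By Theorem~\ref{structure} and Baire's theorem, one of them has product fibres over a non-meagre set $\Sigma$.

For $b\in\Sigma$, the slices $\{\mathrm{pt}\}\times Z_j$ form a connected component of the cycle space of $X'_b$.
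Indeed, a homologous cycle is contracted by the projection to the other factors.
The relative cycle space of $X'\to B'$ has countably many irreducible components, all compact~\cite{Fuj78b,Lie78}.
Shrinking $\Sigma$, we may assume that $e$ is constant and that for each $j$, the slices lie in a fixed component $R_j$.
Replace $B'$ by a component of the fibre product of the Stein factorizations of the normalized $R_j$ which contains a non-meagre set of the points defined by $\Sigma$.
Pull everything back.
Then $R_j\to B'$ has irreducible general fibres, and its universal cycle maps bimeromorphically to $X'$.
This defines $q_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{tensors}}

First take $X'=X$.
A local section $\alpha$ of $R^1f_*\C$ restricts to a single-valued flat section of $\HH^1(M_b,\C)$ over $B^\circ$.
By Lemmas~\ref{tau} and~\ref{extension}, the field $\tau(\alpha)$ extends to a section of $f_*\sT_{X/B}$.
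The fields obtained in this way commute with all vertical polyvector fields.
The identity in~(1) holds over $B^\circ$, hence everywhere by Proposition~\ref{torsion free}.

For~(2), let $\nu\colon X'\to X$ be as in Lemma~\ref{spread}.
Let $\phi\in\HH^2(X,\sO_X)$, and represent its pullback to $M$ by $\bar\sigma$, where $\sigma$ is a holomorphic $2$-form.
We construct one bivector field for the torus part and one for each symplectic factor.

\emph{The torus part.}
The constants $\bar\sigma(\xi,\xi')$, for $\xi,\xi'\in V_b$, define an element $\phi_0\in\bigwedge^2\HH^1(M_b,\C)$, which is flat by~\eqref{kunneth}.
Every field in $\fu_b$ has a zero, so $\sigma(\fu_b,\fc_b)=0$, and $\phi_0$ has type $(0,2)$ by~\eqref{V}.
The smallest subspace of $\HH^1(M_b,\C)$ whose exterior square contains $\phi_0$ is thus a local subsystem of type $(0,1)$.
The polarization is definite on it, so a unipotent monodromy operator acts trivially there.
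Hence Lemma~\ref{extension} applies to
\[ \pi_0=\tfrac12\big({\textstyle\bigwedge^2}\tau\big)(\phi_0), \]
and $\tr\pi_0$ is holomorphic on $X$.
By Lemma~\ref{tau}, on $X'_b$ we have $\pi_0\con[\omega]^2=\phi_0$, and $\pi_0$ commutes with all bivector fields.

\emph{The symplectic part.}
For $b\in\Sigma$, the K\"unneth formula and the vanishing of $\HH^i(F,\sO_F)$ for $i>0$ give
\[ \phi|_{X'_b}=\phi_0+\sum_j\phi|_{Z_j}. \]
Fix $j$ such that $\sigma$ is nonzero on the general fibre of $q_j$.
Then $Z_j$ is symplectic, say of dimension $2k$.
The inverse of $\sigma$ along the fibres of $q_j$ is a meromorphic bivector field $\pi_j$ on $X'$.

\begin{clm}
We have $\int_{X'}|\pi_j|_\omega^2\,\mathrm d\mu<\infty$.
In particular, $\pi_j$ is holomorphic over $B^\circ$ and $\tr\pi_j$ is holomorphic on $X$.
\end{clm}

\begin{proof}
Let $q\colon M''\to R$ be a smooth K\"ahler model of $q_j$, with $M''$ dominating $M$, and let $Y$ be a general fibre.
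Let $\Delta_{M''}$ be the crepant pullback of $\Delta_M$.
Then
\[ N|_Y\equiv0\qquad\text{and}\qquad\operatorname{div}(\sigma^k|_Y)=-\Delta_{M''}|_Y. \]
Indeed, both statements can be checked on a general fibre lying over $\Sigma$.
There $Y$ is a resolution of $Z_j$, and both divisors are its discrepancy divisor.

By Lemma~\ref{descent}, we may assume that the class of $N$ is pulled back from $R$.
After multiplying $\mu$ by a smooth positive function on the compact manifold $M''$, its Ricci form therefore vanishes on the fibres $Y$.
The measure $\mu_Y$ induced on $Y$ is then a constant multiple of $\sigma^k\wedge\bar\sigma^k$.
The contraction of $\sigma^k$ with $\pi_j$ is a constant multiple of $\sigma^{k-1}$.
Up to a universal factor, we thus have
\[ \frac1{\mu_Y(Y)}\int_Y|\pi_j|_\omega^2\,\mathrm d\mu_Y
=\frac{\int_Y\omega^2\wedge\sigma^{k-1}\wedge\bar\sigma^{k-1}}{\int_Y\sigma^k\wedge\bar\sigma^k}=:a_j>0. \]
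This number is cohomological, so it is independent of $Y$.
As $\mu$ has finite mass, the claim follows by Fubini's theorem.
\end{proof}

Let $b\in\Sigma$.
Since $\HH^1(Z_j,\C)=0$, the class of $\omega$ on $X'_b$ is a sum of classes from $Z_j$ and from the complementary factor.
So $\pi_j\con[\omega]^2$ comes from the one-dimensional space $\HH^2(Z_j,\sO_{Z_j})$.
Its product with $\sigma^k$ is a universal nonzero multiple of $\omega^2\wedge\sigma^{k-1}$, as in~\cite[Section~4]{GS21}.
After rescaling $\pi_j$ by a constant depending only on $k$ and $a_j$, we get $\pi_j\con[\omega]^2=\phi|_{Z_j}$.

The variety $Z_j$ has no nonzero vector fields, and its bivector fields are the multiples of the Poisson field $\pi_j$.
By the K\"unneth formula, $\pi_j$ commutes with all bivector fields on $X'_b$.

\emph{Conclusion.}
Put $\pi'=\pi_0+\sum_j\pi_j$ and $\pi_\phi=\tr\pi'/\deg\nu$.
Then $\pi_\phi$ is a vertical bivector field on $X$.
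Let $\pi$ be any vertical bivector field on $X$.
The identities
\[ \pi'\con[\omega]^2=\nu^*\phi,\qquad[\pi',\nu^*\pi]=0 \]
hold on the fibres over the non-meagre set $\Sigma$, hence on all general fibres.
Taking traces, we get $[\pi_\phi,\pi]=0$.
We also see that $\pi_\phi\con[\omega]^2-\phi$ defines a torsion section of $R^2f_*\sO_X$, which is zero by Proposition~\ref{torsion free}.
So we may take for $\Pi$ the span of the $\pi_\phi$, where $\phi$ runs through a basis of $\HH^2(X,\sO_X)$. \qed

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor nef}}

Klt singularities are rational, so Theorem~\ref{main} follows from Theorems~\ref{tensors} and~\ref{criterion}.
The corollary is the case $L=0$. \qed

\end{document}
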